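\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{exm}[thrm]{Example}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\I}{\sqrt{-1}\,}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We classify the isoparametric submanifolds of codimension at least two in the quaternionic and complex hyperbolic spaces, without assuming completeness or homogeneity. They form three explicit families, each built from an isoparametric submanifold of a Euclidean space with totally real normal spaces. As a consequence we determine the polar actions on quaternionic hyperbolic spaces up to orbit equivalence.
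\end{abstract}

\title[Isoparametric submanifolds and polar actions]{Isoparametric submanifolds and polar actions in quaternionic and complex hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}
Following Heintze, Liu and Olmos \cite{HLO}, a submanifold $M$ of a Riemannian manifold is called \emph{isoparametric} if its normal bundle is flat, each normal space is tangent to a totally geodesic submanifold (a \emph{section}), and the nearby parallel submanifolds have constant mean curvature in the radial directions. The basic examples are the principal orbits of polar actions. Here we determine the isoparametric submanifolds of codimension at least two in the hyperbolic spaces $\F H^n$, $\F=\C$ or $\Hq$.

Let $\pi$ be the Hopf map from the quadric $\la z,z\ra=-1$ of $\F^{n,1}$ onto $\F H^n$. We also view $\F H^n$ as the Siegel domain
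\[
\{(v,p)\in\F^{n-1}\times\F:\ h>0\},\qquad h=-|v|^2-2\operatorname{Re}p,
\]
and write $v^\nu$ for the orthogonal projection of $v$ to a real subspace $\nu$. A submanifold $L$ of a real subspace $\nu\subset\F^m$ will be called \emph{admissible} if it is compact, connected and isoparametric in $\nu$, the distance to the origin is constant on it, and its normal spaces in $\nu$ are totally real. We allow $L$ to be a point. The main result is the following.

\begin{thrm}\label{t:main}
Let $M$ be a connected isoparametric submanifold of $\F H^n$, $n\ge2$, of positive dimension and of codimension at least two. Up to an isometry, $M$ is an open subset of one of the following submanifolds, in which $L\subset\nu$ is admissible.
\begin{enumerate}[(A)]
\item $\pi\{\sqrt{1+|y|^2}\,x+y:\ x\in\pi^{-1}(O),\ y\in L\}$, where $\F^{n,1}=\F^{j,1}\oplus\nu$, $\nu=\F^{n-j}$, $0\le j\le n$. Here $O\subset\F H^j$ is an orbit of maximal dimension of the connected stabilizer of a totally geodesic $P\subset\F H^j$. The submanifold $P$ is $\F H^j$, or a totally real $\R H^j$, or, when $\F=\Hq$, either $\C H^j$ or (for $j=1$) a hyperplane of $\Hq H^1\cong\R H^4$.
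\item $\{v^\nu/\sqrt h\in L\}$, where $\nu$ is a real subspace of $\F^{n-1}$.
\item $\{h=1,\ v^\nu\in L\}$, where $\nu$ is a real subspace of $\F^{n-1}$.
\end{enumerate}
Conversely, all these submanifolds are isoparametric.
\end{thrm}

For real hyperbolic spaces the corresponding classification is due to Wu \cite{Wu}. In the other hyperbolic spaces the only complete result in higher codimension that we know of concerns $\C H^2$ \cite{DDV}; see \cite{Sur} for a survey. Isoparametric hypersurfaces of $\C H^n$ were classified in \cite{DDS}. When $L$ is the unit sphere of $\nu$, (B) is one of the hypersurfaces constructed in \cite{BB,DD}. For the projective spaces we refer to \cite{Do,DG,DMR}.

Polar actions have so far been classified on no symmetric spaces of non-compact type other than $\R H^n$ and $\C H^n$ \cite{Wu,DDK}, cf.\ \cite{DL}. On $\Hq H^n$ the known cases are those of reductive algebraic groups \cite{Ko}, of cohomogeneity one \cite{DDR}, and of actions without singular orbits \cite{DL}. Theorem~\ref{t:main} settles the remaining ones. To each family we attach a submanifold $P$ and a group $G_P$ transitive on it. In (A), $G_P$ is generated by the transvections along $P$. In (C), $P=\{h=1,\ v^\nu=0\}$ and $G_P$ consists of the Heisenberg translations preserving $v^\nu$. In (B), $P=\{v^\nu=0\}$ and $G_P$ is generated by these translations and the dilations.

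\begin{thrm}\label{t:polar}
Let $H$ be a non-trivial closed connected group of isometries of $\Hq H^n$, $n\geq 2$, of cohomogeneity at least two. Then $H$ acts polarly if and only if, up to conjugation, it has the same orbits as a group $Q\,G_P$ of the following kind. The group $Q$ is compact and connected, preserves $P$, normalizes $G_P$, fixes a point of $P$ and contains the isotropy group of $G_P$ there. Its representation on the normal space of $P$ is polar with a totally real section.
\end{thrm}

The same proof recovers the theorem of \cite{DDK} on $\C H^n$. As in that theorem, the answer is given in terms of Euclidean data. The Cayley plane has no Hopf lift and is not considered here.

Both results follow from the structure theorem, Theorem~\ref{t:structure}. The aim of finding a parallel form comes from Ivanov, Minchev and Vassilev \cite{IMV}, who showed that a quaternionic contact hypersurface of $\Hq^{n+1}$ is a quadric. They first normalize the induced structure by a volume condition. They then play $Sp(1)$-invariance against a Codazzi type identity and obtain, from the second fundamental form, a Hermitian form which is parallel along the hypersurface, hence constant. We obtain a parallel Hermitian form along $\pi^{-1}(M)$ in the flat space $\F^{n,1}$; this lift was used in \cite{DDS}. Our second fundamental form is not $Sp(1)$-invariant, and the shape operators may have complex eigenvalues and Jordan blocks, so a different argument is needed. A normalization by the volume density yields Cartan's formula \cite{Ca} without the hypothesis on multiplicities made in \cite{Ha}, together with a second identity. These identities express an absence of logarithms of the kind studied in \cite{DuG,CFV}.

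\begin{conv}
We use the following notation.
\begin{enumerate}[a)]
\item $E=\F^{n,1}$ is a right vector space with Hermitian form $\la.,.\ra_\F$. Orthogonality refers to the real part $\la.,.\ra$, and $\Box$ is the corresponding Laplacian. Dimensions are real.
\item $q=\dim\IM\F\in\{1,3\}$. For a unit $a\in\IM\F$ we let $\C_a=\R+\R a$. The unit of complexifications is $\sqrt{-1}$.
\item A real subspace is totally real if $\la.,.\ra_\F$ is real on it.
\item $\tilde P=\pi^{-1}(P)$ for every submanifold $P\subset\F H^n$.
\end{enumerate}
\end{conv}

\section{Preliminaries}
\subsection{The Hopf lift}
The tangent space of $\F H^n$ at $\pi(z)$ is identified with the positive definite space $(z\F)^\perp$. The sectional curvatures lie in $[-4,-1]$. By \cite{Wo} and duality, the tangent space of a totally geodesic submanifold is totally real, an $\F$-subspace, a totally complex subspace, or a real subspace of a quaternionic line. The Siegel domain is the chart $\lambda=1$ in coordinates $(\lambda,v,p)$ on $E$ with
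\[
\la(\lambda,v,p),(\lambda',v',p')\ra_\F=\bar\lambda p'+\bar p\lambda'+\la v,v'\ra_\F .
\]

Let $P\subset\F H^n$ have tangent space $T$, normal space $\nu_P$ and shape operators $A_\xi$. Then $T_z\tilde P=z\IM\F\oplus T$ has index $q$. The shape operators $S_x=-(dx)^\top$ of $\tilde P\subset E$ are $S_z=-1$ and
\begin{equation}\label{e:S}
S_\xi(zc+X)=z\,B_\xi^*X+A_\xi X-B_\xi c,\qquad \xi\in\nu_P,\ c\in\IM\F,\ X\in T,
\end{equation}
where $B_\xi c$ is the projection of $\xi c$ to $T$. In particular
\begin{equation}\label{e:trace}
\tr S_\xi^2=|A_\xi|^2-2|B_\xi|^2 .
\end{equation}
The space $z\ker B_\xi\subset\ker S_\xi$ is negative definite. If $S_\xi$ has $m$ pairs of non-real eigenvalues, counted with multiplicity, then their generalized eigenspaces span a real subspace of signature $(m,m)$. Hence
\begin{equation}\label{e:rank}
\operatorname{rank}B_\xi\ge m.
\end{equation}

\subsection{Isoparametric submanifolds}\label{ss:iso}
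Let $M$ have flat normal bundle and sections. We use these facts from \cite[Section 2]{HLO}. Locally, the parallel submanifolds foliate a neighborhood of $M$ orthogonally to the sections, and the projection to a section $\Sigma$ is a Riemannian submersion. The submanifold $M$ is isoparametric if and only if its projection to each nearby parallel submanifold has constant Jacobian. This Jacobian is then a function $\omega$ on $\Sigma$, and functions constant along the leaves satisfy
\begin{equation}\label{e:basic}
\Delta f=\omega^{-1}\operatorname{div}_\Sigma(\omega\nabla f).
\end{equation}
In that case the mean curvature vector of $M$ is parallel, so $M\subset\F H^n$ is real analytic by elliptic regularity. It therefore suffices to identify an open subset of $M$.

We also use the Euclidean theory \cite{Te,PT}. A connected isoparametric submanifold of a Euclidean space is an open part of the product of an affine subspace and a compact isoparametric submanifold $L$ lying in a sphere. The parallel and focal manifolds of $L$, called leaves, are the level sets of a polynomial map. Each leaf meets a normal space of $L$ in an orbit of the group generated by the reflections in the focal hyperplanes. The dimension of the leaf through $y$ is the sum of the multiplicities of the focal hyperplanes not containing $y$. An invariant orthogonal splitting of the normal space splits the foliation as a product.

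\begin{lemma}\label{l:lift}
Let $M\subset\F H^n$ have totally real normal spaces. Then $M$ is isoparametric if and only if $\tilde M\subset E$ has flat normal bundle and $S_x$ has constant characteristic polynomial for each parallel normal field $x$.
\end{lemma}
\begin{proof}
Sections exist automatically. The derivative of a lifted normal field $\xi$ along $za$ is $\xi a$, which is tangent to $\tilde M$. So the parallel normal fields of $\tilde M$ are spanned by $z$ and the lifts of those of $M$. For such a field $x$ close to $z$ with $\la x,x\ra=-1$, the Jacobian $\omega$ equals $\det(-S_x)$, because the Hopf fibres have equal volume. The claim follows since $\det(-S_x)$ is a homogeneous polynomial in $x$ and $S_z=-1$.
\end{proof}

\section{The structure of an isoparametric submanifold}

\begin{thrm}\label{t:structure}
Let $M$ be as in Theorem~\ref{t:main}. Then its normal spaces are totally real. After passing to an open subset, either
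\begin{enumerate}[(i)]
\item $\tilde M$ has a null parallel normal field $\ell\neq0$ such that $d\ell$ takes values in $\ell\IM\F$,
\end{enumerate}
or $\tilde M$ has a parallel normal field $o$, $\la o,o\ra=-1$, which maps it submersively onto the lift of a submanifold $P$ with one of the following properties.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item $P$ is open in one of the totally geodesic submanifolds listed in (A). The tangent spaces of $\tilde M$ split along $E=E'\oplus E'^\perp$, where $E'$ is the $\F$-span of $\tilde P$.
\item The second fundamental form of $P$ determines a constant null line $\ell\F$, orthogonal to all normal spaces $\nu_P$. With $U_0=\ell\F\cap T\tilde P$, the shape operators of $\tilde P$ satisfy $S_\xi(U_0^\perp)\subset U_0$, $\xi\in\nu_P$.
\end{enumerate}
\end{thrm}

Thus in every case the second fundamental form gives a parallel Hermitian form along $\tilde M$, namely $|\la\ell,.\ra_\F|^2$ or the metric of $E'$. This is the counterpart of \cite[Theorem 3.1]{IMV}. We first check the models, which proves the converse part of Theorem~\ref{t:main}.

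\begin{exm}\label{e:models}
The submanifolds (A), (B) and (C) are isoparametric.
\end{exm}
\noindent In (A) the lift is the product of $L$ and a multiple of $\tilde O$. Note that $L$ is invariant under unit scalars, since its position vector lies in a totally real normal space. So it is enough to check Lemma~\ref{l:lift} for $O$. This is clear when $O$ is $\F H^j$ or a homogeneous hypersurface. In the remaining case $\tilde O$ is an orbit of $SO_0(j,1)\times SO(4)$ in $\Hq^{j,1}=\R^{j,1}\otimes\R^4$. The diagonal matrices form a totally real subspace, orthogonal to every orbit it meets, and by the singular value decomposition it is a normal space of $\tilde O$. Hence the equivariant normal fields are parallel, and they have constant eigenvalues.

In (B) and (C) put $\Psi=v^\nu/\sqrt h$, and for a parallel normal field $\xi$ of $L$ let
\[
z=(1,v,p)/\sqrt h,\qquad \xi^*=(0,\xi,-\IM\la v,\xi\ra_\F),\qquad\ell=(0,0,1),
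\]
extended equivariantly to $\tilde M$. The normal space is spanned by $z$, the $\xi^*$ and, in case (C), $\ell$. It is totally real. Let $T^0\subset T\tilde M$ consist of the vectors with real first coordinate. On $T^0$ we have $d\ell=0$ and $d\xi^*\in(0,d\xi,0)+\ell\IM\F$, which is tangent. So these normal fields are parallel. The operators $S_{\xi^*}$ and $S_\ell$ preserve the filtration
\[
T\tilde M\supset T^0\supset T^0\cap\ker d\Psi\supset\ell\IM\F\supset0 .
\]
They act as zero on its quotients, except that $S_{\xi^*}$ induces the shape operator of $L$ on the second one. Lemma~\ref{l:lift} applies.

In all three cases the parallel submanifolds have the same form, with $L$, $O$ and the level of $h$ replaced by parallel ones.

\subsection{Proof of Theorem~\ref{t:structure}}
We normalize functions on a section by the factor $\omega^{-1/2}$. This turns \eqref{e:basic} into a Schr\"odinger operator, whose potential is restricted by Lemma~\ref{l:rational} of the Appendix.

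\begin{lemma}\label{l:sections}
The normal spaces of $M$ are totally real.
\end{lemma}
\begin{proof}
Let $2\rho=\dim E-2$ and $\varrho=\sqrt{-\la x,x\ra}$. A function $f$ on $\F H^n$ satisfies $\Box(\varrho^{\sigma-\rho}f)=\varrho^{\sigma-\rho-2}(\Delta+\rho^2-\sigma^2)f$. Let $b$ be a Busemann function of $\Sigma$, so $\Delta_\Sigma b=2\rho_\Sigma$ is a positive constant. Put
\[
\varphi=\log\varrho+b,\qquad a_0=\varrho^{-\rho}\omega^{-1/2}e^{-\rho_\Sigma b},\qquad V=\omega^{-1/2}\Delta_\Sigma\,\omega^{1/2}+\rho_\Sigma^2-\rho^2 .
\]
For a function $\psi$ on $\Sigma$, \eqref{e:basic} gives
\[
\Box(e^{\sigma\varphi}a_0\psi)=\varrho^{-2}e^{\sigma\varphi}a_0\big(2(\sigma-\rho_\Sigma)\la\nabla b,\nabla\psi\ra+\Delta_\Sigma\psi-V\psi\big).
\]
So Lemma~\ref{l:rational} applies to $a_0$ and $a_1=a_0\psi$ when $2\la\nabla b,\nabla\psi\ra=V$. Given a unit normal $\xi$, choose $b$ with gradient $\xi$. The ray $z+\tau(\xi-z)$ projects to $\exp r\xi$, where $e^{-2r}=1-2\tau$. Hence $V(\exp r\xi)$ is the $r$-derivative of a rational function of $e^{2r}$. In particular, its analytic continuation cannot have a finite non-zero limit as $r\to\infty$.

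Let $DX=X+\xi B_\xi^*X$. This is the square root of minus the Jacobi operator of $\xi$. It preserves $T=TM$ because $\Sigma$ is totally geodesic, and $\tr D|_T=2\rho-2\rho_\Sigma$. We have
\[
\omega(\exp r\xi)=\det\big(\cosh rD-D^{-1}\sinh (rD)A_\xi\big)=\sum_{|l|\le2\rho-2\rho_\Sigma}c_l(\xi)e^{lr}
\]
with smooth $c_l$. Let $l$ be maximal with $c_l\not\equiv0$, and take $\xi$ with $c_l(\xi)\ne0$. The angular part of $\Delta_\Sigma$ decays exponentially, so $V(\exp r\xi)\to(l/2+\rho_\Sigma)^2-\rho^2$. This forces $l=2\rho-2\rho_\Sigma$. Thus $D-A_\xi$ is invertible.

Suppose the normal spaces $\nu_M$ are not totally real. We work on an open set where their type is constant, and extend $\xi$ to a parallel field. By the list of types, we can choose a local lift $z$ of $M$ such that $\xi i\in\nu_M$. For $\ell=z+\xi$ we obtain from \eqref{e:S}
\[
d\ell(X)\equiv(D-A_\xi)X\mod\ell\F .
\]
Hence the 1-form $\la\ell i,d\ell\ra$ vanishes, and differentiating it gives $\la d\ell(X)i,d\ell(Y)\ra=0$. Since $D-A_\xi$ is onto, $\la Xi,Y\ra=0$ on $T\cap(\xi\F)^\perp=(\nu_M+\xi\F)^\perp$. For each type this space is invariant under $i$, and it is non-zero because $n\ge2$ and $T\ne0$. This is a contradiction.
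\end{proof}

Let $\N$ be the Lorentzian vector space of parallel normal fields of $\tilde M\subset E$. The operators $S_x$, $x\in\N$, commute by the Ricci equation. By Lemma~\ref{l:lift} there are constant vectors $\alpha_i\in\N\otimes\C$, the \emph{roots}, such that $-S_x$ has the single eigenvalue $\alpha_i(x)=\la\alpha_i,x\ra$ on a joint generalized eigenspace $E_i$ of constant multiplicity $m_i$. The roots are pairwise non-proportional, as $\alpha_i(z)=1$. On $\N$ we have $\omega=\prod\alpha_i(x)^{m_i}$, and $\Box f=\omega^{-1}\operatorname{div}_\N(\omega\nabla f)$ for functions constant on the parallel submanifolds of $\tilde M$.

\begin{lemma}\label{l:cartan}
Let $\beta_i=\frac14m_i(m_i-2)\la\alpha_i,\alpha_i\ra$. On the complex hyperplane $\alpha_i(x)=0$ we have
\begin{equation}\label{e:cartan}
\sum_{l\ne i}\frac{m_l\la\alpha_i,\alpha_l\ra}{\alpha_l(x)}=0,\qquad
\beta_i\sum_{l\ne i}\frac{\beta_l\la\alpha_i,\alpha_l\ra}{\alpha_l(x)^3}=0 .
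\end{equation}
\end{lemma}
\begin{proof}
Take a null $e\in\N$ with all $\alpha_i(e)\neq0$, and denote $\partial_e$ by a prime. We apply Lemma~\ref{l:rational} to $\varphi=\la e,x\ra$ and $a_j=\omega^{-1/2}\psi_j$, $\psi_0=1$. The transport equations become $2\psi_j'=(V-\Box_\N)\psi_{j-1}$, where now
\[
V=\omega^{-1/2}\Box_\N\omega^{1/2}=\sum_i\frac{\beta_i}{\alpha_i(x)^2}+\frac14\sum_{i\ne l}\frac{m_im_l\la\alpha_i,\alpha_l\ra}{\alpha_i(x)\alpha_l(x)} .
\]
So the $\psi_j'$ have no residues on the lines $x+\tau e$ with $x$ near $z$. These lines, complexified, meet $\{\alpha_i=0\}$ in a Zariski dense set. For $j=1$ we get the first identity. The double sum in $V$ then has no poles. As it has degree $-2$,
\begin{equation}\label{e:cross}
\sum_{i\ne l}\frac{m_im_l\la\alpha_i,\alpha_l\ra}{\alpha_i(x)\alpha_l(x)}=0 .
\end{equation}
We can therefore take $\psi_1=-\sum\beta_i/(2\alpha_i(e)\alpha_i(x))$ and $\psi_2=\frac12\psi_1^2+\chi$, where $\chi$ is the linear combination of the $\alpha_i(x)^{-2}$ with $2\chi'=-\Box_\N\psi_1$. Then
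\[
2\psi_3'=\big(\tfrac13\psi_1^3+2\psi_1\chi\big)'-\Box_\N\chi-\la\nabla\psi_1,\nabla\psi_1\ra .
\]
Only the last term can have a residue. At $\alpha_i=0$ its residue is $\alpha_i(e)^{-3}$ times the left side of the second identity.
\end{proof}

\begin{lemma}\label{l:roots}
A null root is real and orthogonal to all roots. If there is no null root, then there is $o\in\N$, $\la o,o\ra=-1$, such that each root is proportional to a real vector of $\mathfrak a=\N\cap o^\perp$, to $o$, or to a vector $o\pm\I y_j$ with $0\neq y_j\in\mathfrak a$. For the roots in $\mathfrak a$ the spaces $E_i$ are positive definite.
\end{lemma}
\begin{proof}
On $\{\alpha_i=0\}$ two forms $\alpha_l$ are proportional exactly when they lie in one plane through $\alpha_i$. So \eqref{e:cartan} holds separately in each plane spanned by two roots.

If the plane is non-degenerate, let $\mu_l\in\C\cup\{\infty\}$ be the slopes of its roots in null coordinates. The first identity reads $\sum_{l\neq i} m_l(\mu_i+\mu_l)/(\mu_i-\mu_l)=0$. Take $|\mu_i|$ maximal. It cannot be infinite, and the real parts of the terms have the signs of $|\mu_i|-|\mu_l|$. Hence all $|\mu_l|$ are equal and non-zero. So the roots of the plane are non-null and make real angles $\theta_i-\theta_l$ with each other, and \eqref{e:cartan} becomes
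\begin{equation}\label{e:plane}
\sum_{l\ne i}m_l\cot(\theta_i-\theta_l)=0,\qquad(m_i-2)\sum_{l\ne i}m_l(m_l-2)\frac{\cos(\theta_i-\theta_l)}{\sin^3(\theta_i-\theta_l)}=0 .
\end{equation}
If the metric of the plane has rank one, its non-null roots are proportional to $e_1+t_le_0$, with $e_0$ in the radical. Then $\sum_{l\ne i}m_l/(t_i-t_l)=0$. This fails at an extreme point of the convex hull of the $t_l$, unless there is only one such root.

Consequently two non-null roots make a real angle, and a null root is orthogonal to every root. In particular a null root is orthogonal to its conjugate, so it is real, because $\N$ is Lorentzian.

Let $\alpha_i$ be real and spacelike. Take a timelike $x$ annihilated by $\alpha_i$ and by no other root. Since $S_x(za)=-xa$, the kernel of $S_x$ lies in the positive definite space $(x\F)^\perp$. So it is the whole generalized kernel $E_i$. As $T\tilde M$ is indefinite, some root is not of this kind.

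Suppose there is no null root. Rescale the roots to $\la\alpha_i,\alpha_i\ra=1$ and write $\alpha_i=p_i+\I p_i'$. The numbers $\la\alpha_i,\alpha_l\ra$ and $\la\alpha_i,\bar\alpha_l\ra$ are real, so $p_i\perp p_l'$ for all $i,l$. If $p_i'\ne0$, then $1+2\la p_i',p_i'\ra=\la\alpha_i,\bar\alpha_i\ra<1$, so $p_i'$ is timelike. It remains to show that the $p_i'$ span a line. This will follow if the metric is positive semi-definite on the real span $\mathcal R=\operatorname{span}\{p_i\}\oplus\I\operatorname{span}\{p_i'\}$ of the roots, where it is real and non-degenerate.

After changing signs, a generic $\zeta\in\mathcal R$ is a positive combination of a basis of roots. Choose a chamber of the hyperplanes $\alpha_i=0$ in $\mathcal R$ on which this basis is positive. The function $\la\zeta,x\ra-\sum m_i\log|\alpha_i(x)|$ attains its minimum on the chamber. There $\zeta=\sum m_i\alpha_i/\alpha_i(x)$, and \eqref{e:cross} gives $\la\zeta,\zeta\ra=\sum m_i^2/\alpha_i(x)^2>0$.
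\end{proof}

\begin{lemma}\label{l:null}
If there is a null root, then (i) holds.
\end{lemma}
\begin{proof}
The root is $-\ell$, where $\ell=z+\xi$ and $\xi$ is a unit normal of $M$. By Lemma~\ref{l:roots}, $S_\ell=S_\xi-1$ is nilpotent. The map $B=B_\xi$ is isometric, and
\[
\det(s-S_\xi)=s^q\det(s-A_\xi+s^{-1}BB^*)
\]
has no zero $s>1$. Hence $1-A_\xi+BB^*\ge0$. The trace of this operator is $\dim\tilde M-\tr S_\xi=0$, so $A_\xi=1+BB^*$. Now \eqref{e:S} gives $S_\ell(zc+X)=\ell\,(B^*X-c)$.
\end{proof}

From now on there is no null root. Let $E_{\mathfrak a}$ be the sum of the $E_i$ with $\alpha_i\in\mathfrak a$. The differential $do=-S_o$ vanishes on $E_{\mathfrak a}$ and is invertible on its orthogonal complement. So, locally, $o$ is a submersion onto a lift $\tilde P$ with normal space $\nu_P=\mathfrak a\oplus E_{\mathfrak a}$. Choose the sign of $o$ so that
\begin{equation}\label{e:z}
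z=c_0\,o+x_0,\qquad c_0>0,\quad x_0\in\mathfrak a .
\end{equation}
Along a fibre of $o$ the vector $x_0$ describes a submanifold of the Euclidean space $\nu_P$. Its tangent space is $E_{\mathfrak a}$, its parallel normal fields form $\mathfrak a$, and its principal curvatures are constant. It is therefore open in an admissible $L_P\subset\nu_P$, whose focal hyperplanes are given by the roots in $\mathfrak a$.

In the rest of this section $S_\xi$, $A_\xi$, $B_\xi$ and $T$ refer to $P$, and $d=\dim P$. Let $m_0\geq 0$ be the multiplicity of the root $o$, let $m_1,\dots,m_g$ be those of $o\pm\I y_1,\dots,o\pm\I y_g$, and put $m=m_1+\dots+m_g\le q$. For $x\in\mathfrak a$ we have $S_x=-dx\circ(do)^{-1}$, whence
\begin{equation}\label{e:char}
\det(s-S_x)=s^{m_0}\prod_{j=1}^g\big(s^2+\la y_j,x\ra^2\big)^{m_j},\qquad d+q=m_0+2m .
\end{equation}
We now use an argument that goes back to M\"unzner. The coefficients of $\det(s-S_\xi)$ are polynomials in $\xi\in\nu_P$. They are constant along the leaves determined by $L_P$ on an open set, hence everywhere. So the reflection in each root in $\mathfrak a$ preserves the set $\{\pm y_j\}$ with its multiplicities. The foliation thus splits along $\nu_P=\nu_1\oplus\nu_2$, where $\nu_1$ has the section $\operatorname{span}\{y_j\}$. A vector of $\nu_1$ and a vector of $\nu_2$ lie in a common totally real section, so $\nu_1\perp\nu_2\F$. Put $k_1=\dim\nu_1$.

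Give $\IM\F\oplus T$ its Euclidean metric. By \eqref{e:S}, for a unit $\xi$ the skew part of $S_\xi$ has norm $\|B_\xi\|\le1$. Therefore $|y_j|\le1$.

\begin{lemma}\label{l:ortho}
The vectors $y_j$ are orthonormal. The root in the direction of $y_j$ has multiplicity $m_0$ (it is absent if $m_0=0$). If $g\ge2$, then $m_1=\dots=m_g=1$, and each $y_j\pm y_l$, $j\ne l$, is the direction of a root of multiplicity one.
\end{lemma}
\begin{proof}
Consider a plane whose only roots are at angles $\pm\phi$, $0$ and $\pi/2$, with multiplicities $\mu$, $\mu_0\ge0$ and $\mu_\infty\ge0$. Let $t=\tan^2\phi\le1$ and $\mu\in\{1,3\}$. At $\phi$ the equations \eqref{e:plane} read
\[
2\mu_\infty t=2\mu_0+\mu(1-t),\qquad8\mu_0(\mu_0-2)-8\mu_\infty(\mu_\infty-2)t^2+\mu(\mu-2)(1-t^2)=0 .
\]
Eliminating $\mu_\infty$ gives $(1-t)\big(8\mu_0-\mu(3t-1)\big)=0$. Since $\mu(3t-1)\le6$,
\begin{equation}\label{e:two}
\text{either}\quad t=1,\qquad\text{or}\quad t=\tfrac13,\ \mu_0=0,\ \mu_\infty=\mu .
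\end{equation}

We picture the root $o+\I y$ as the point $y\in\mathfrak a$, and the roots in $\mathfrak a$ as points at infinity. Planes of roots become lines. The angle between $y$ and $y'$ is the Euclidean angle between $(1,y)$ and $(1,y')$.

Suppose $y_j$ and $y_l$ are linearly independent. The line through $y_j$ and $\pm y_l$ misses $0$. So it contains at most three finite roots, of total multiplicity at most $3$, and their mutual angles are acute. At an outermost one, the first equation \eqref{e:plane} forces a root at infinity on the line. The reflection in that root interchanges the two outermost points. They therefore have equal length and multiplicity one. Now \eqref{e:two} applies with $t<1$. It shows that $y_j$ and $\pm y_l$ are the only finite roots on the line, that the root at infinity is simple, and that
\[
\frac{1\pm\la y_j,y_l\ra}{1+|y_j|^2}=\cos\frac\pi3 .
\]
Using both signs we get $y_j\perp y_l$ and $|y_j|=|y_l|=1$. Thus all the $y_j$ are orthonormal, unless they are all collinear.

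Suppose they are collinear. Let $t_j=|y_j|^2$, with $t=t_1$ the largest. The root at infinity on their line has multiplicity $k_1-1$, and \eqref{e:plane} at $y_1$ gives
\begin{equation}\label{e:line}
(k_1-1)t=m_0+\tfrac12m_1(1-t)+\sum_{j>1}2m_j\frac{t(1+t_j)}{t-t_j} .
\end{equation}
By Lemma~\ref{l:dim} of the Appendix, $k_1\le d$ unless $(q,m)=(3,1)$. There are three cases.

If $g\ge2$, then $q=3$ and $m_1\le2$. By \eqref{e:line}, $k_1>1+m_0+2(m-m_1)=d+4-2m_1\ge d$, which is impossible.

If $g=1$ and $m=2$, then \eqref{e:line} says $k_1t=d$, so $t=1$.

If $g=1$ and $m\neq2$, the second alternative in \eqref{e:two} would give $k_1=m+1$ and $d=2m-q$. This contradicts $k_1\le d$ when $m=q$, and $d\ge0$ when $(q,m)=(3,1)$. So again $t=1$.

Finally, the first equation \eqref{e:plane} on the line through $\pm y_j$ shows that its root at infinity has multiplicity $m_0$.
\end{proof}

\begin{lemma}\label{l:geodesic}
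If $g\ge1$, or if $g=0$ and $B$ vanishes identically, then (ii) holds and $E'=o\F\oplus T\oplus\nu_1$.
\end{lemma}
\begin{proof}
If $g=0$ and $B=0$, then $T$ is an $\F$-subspace and $\nu_1=0$. Let $g\ge1$, and let $\xi$ lie in the leaf through $y_1$. Then $\sqrt{-1}$ is an eigenvalue of $S_\xi$ of multiplicity $m_1$. For the Euclidean metric, the operator $-\I S_\xi-1$ has non-positive Hermitian part. So its eigenvalue $0$ is semisimple, and its kernel lies in the kernel of the Hermitian part. Hence $B_\xi$ has the singular value $1$ at least $m_1$ times, that is,
\begin{equation}\label{e:hopf}
\dim\{a\in\IM\F:\ \xi a\in T\}\ge m_1 .
\end{equation}

Let $m_1=1$. By Lemma~\ref{l:ortho}, the roots in $\operatorname{span}\{y_j\}$ can only have the directions $y_j$ and $y_j\pm y_l$, and $k_1=g(m_0+g)=g(d+q-g)$. The cone over the leaf through $y_1$ has dimension $1+m_0+2(g-1)=d+q-1$. By \eqref{e:hopf} it is covered by the spaces $\nu_1\cap Ta$, $a\in S^{q-1}$, which have dimension at most $d$. So $Ta\subset\nu_1$ for an open set of $a$, and by linearity for all $a$. Thus $T$ is totally real and $qd\le g(d+q-g)$. Since $d\ge g$ by \eqref{e:rank}, we find $g=\min(d,q)$ and $\nu_1=T\IM\F$.

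Let $m_1=2$. Then $g=1$, $k_1=d$, and \eqref{e:hopf} holds for all $\xi\in\nu_1$. Let $J_a\xi\in\nu_1$ be the normal part of $\xi a$. For each $\xi$ the vectors $J_a\xi$ span at most a line. A non-zero skew map has rank at least two, so the $J_a$ are proportional to each other. We may assume $J_j=J_k=0$. Then $T=\nu_1j=\nu_1k$, so $T$ is totally complex.

Let $m_1=3$. Then $k_1=d-2$ and $\nu_1\IM\Hq\subset T$. So $\nu_1$ is totally real and $3k_1\le d$. Hence $k_1=1$ and $T=\nu_1\IM\Hq$.

In every case $T\oplus\nu_1$ is the $\F$-span of $T$. If $g\geq1$ and $\xi_1$ is the $\nu_1$-part of $\xi\in\nu_P$, we have $|B_\xi|^2=m_1|\xi_1|^2$, while $\tr S_\xi^2=-2m_1|\xi_1|^2$ by \eqref{e:char}. If $g=0$ both quantities vanish. By \eqref{e:trace}, $P$ is totally geodesic, and $T$ is of one of the types in (A). The space $T\tilde M=T\tilde P\oplus E_{\mathfrak a}$ splits as claimed, because each $E_i\subset E_{\mathfrak a}$ lies in $\nu_1$ or in $\nu_2=E'^\perp$.
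\end{proof}

In the remaining case the parallel form comes from the Codazzi equation and the invariance under scalars.

\begin{lemma}\label{l:nilp}
If $g=0$ and $B$ does not vanish identically, then (iii) holds on an open subset.
\end{lemma}
\begin{proof}
All $S_\xi$ are nilpotent. A nilpotent self-adjoint operator is an orthogonal sum of Jordan blocks with bases $e_1,\dots,e_N$, $e_j\mapsto e_{j-1}$, and $\la e_j,e_l\ra=\varepsilon\delta_{j+l,N+1}$, $\varepsilon=\pm1$ \cite{GLR}. The rank of a block is at most twice its index, with equality only if $N$ is odd and $\varepsilon=1$. Let $r=\operatorname{rank}B_\xi$. The orthogonal complement of $o\ker B_\xi$ has index $r$, and $\operatorname{rank}S_\xi\ge2r$ by \eqref{e:S}. So all blocks with $N>1$ are odd with $\varepsilon=1$, and $\sum(N-1)/2=r\le q$.

Let $\mathcal T$ be the tube formed by the points $z=o\cosh1+\xi\sinh1$, $|\xi|=1$. It is a hypersurface of the quadric with tangent space $T\tilde P\oplus E_+$, where $E_+=\nu_P\cap\xi^\perp$. Adding $\tanh1$ to its shape operator for the outer normal, we obtain a Codazzi tensor $R$ with
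\[
R|_{T\tilde P}=\frac{S_\xi}{\cosh1\,(\cosh1-S_\xi\sinh1)},\qquad R|_{E_+}=\delta=\tanh1-\coth1,\qquad R(za)=-\frac{\xi a}{\cosh1}.
\]
On $T\tilde P$ it has the same normal form as $S_\xi$. We work on an open set where this normal form is constant and $r\ge1$, and choose smooth Jordan frames. The tensor $C(W,X,Y)=\la(\nabla_WR)X,Y\ra$ is totally symmetric. The invariance of $R$ under unit scalars gives
\begin{equation}\label{e:vertical}
C(za,X,Y)=\la(RX)a,Y\ra+\la(RY)a,X\ra,\qquad a\in\IM\F .
\end{equation}

\emph{Step 1: a second order identity.} We run the classical proof of Cartan's formula over a ring with nilpotents. For a block $e$ put $e(s)=\sum e_js^{j-1}$, where $s^{N}=0$, so that $Re(s)=se(s)$. Let $e,e'$ be blocks of the same size $N$, possibly equal, and let $X=e(s)$, $Y=e'(t)$. Then
\[
C(X,X,.)=C(Y,Y,.)=0,\qquad C(X,Y,.)=(s-R)\nabla_YX=(t-R)\nabla_XY .
\]
Differentiating the first two equations and using the others, we get
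\[
(\nabla_XC)(Y,X,Y)-(\nabla_YC)(X,X,Y)=-2(s-t)\la\nabla_YX,\nabla_XY\ra .
\]
By the Ricci identity and the Gauss equation, the left side is a multiple of $(s-t)(\la X,X\ra\la Y,Y\ra-\la X,Y\ra^2)$. This is $O(2N-1)$, where $O(l)$ denotes terms of total degree at least $l$.

For any block $f$ let $c_f=C(X,Y,f(w))$, an element of $\R[s,t,w]/(s^N,t^N,w^{N_f})$. Let $c_+$ be the $E_+$-part of $C(X,Y,.)$. Both are divisible by $s-t$, and
\[
c_f=(s-w)p_f=(t-w)p_f',\qquad p_f=\la\nabla_YX,f(w)\ra,\quad p_f'=\la\nabla_XY,f(w)\ra .
\]
Since $(s-t)p_fp_f'=c_f(p_f'-p_f)$, expanding in the frame gives
\begin{equation}\label{e:second}
\sum_f\varepsilon_f\,[w^{N_f-1}]\,c_f(p_f'-p_f)+\frac{(s-t)\la c_+,c_+\ra}{(s-\delta)(t-\delta)}=O(2N-1).
\end{equation}
Here $[w^l]$ extracts a coefficient. Whatever is annihilated by $s-w$ or by $t-w$ is annihilated by $c_f$. So in \eqref{e:second} we may replace $p_f$ and $p_f'$ by any quotients of $c_f$ by $s-w$ and $t-w$. In particular, if $c_f=O(l)$, then the term of $f$ is $O(2l-N_f)$. Put $\Pi=(s-t)(s-w)(t-w)$.

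\emph{Step 2: there is no block of size $5$ or $7$.} Let $e=e'$ be such a block, so $\F=\Hq$. All $c_f$ and $c_+$ are symmetric in $s,t$, and $c_e$ is symmetric in $s,t,w$. The divisibility conditions determine their lowest terms.

First, $c_+=\gamma_+(s-t)^2+O(3)$. If $N_f=1$, the terms of $c_f$ of degree at most $4$ are divisible by $st(s-t)^2$, so $c_f=O(4)$.

If $N_f=3$, then $N=5$. Putting $t=s$ shows that the part of $c_f$ of degree at most $4$ is $(s-t)^2G$ with $\deg G\le2$. Putting $s=w$ shows that $w^3$ divides $G(w,t,w)$, which therefore vanishes. Thus $c_f=\gamma_f(s-t)\Pi+O(5)$.

If $N=7$, then $c_e=\gamma_e\Pi^2+O(7)$. If $N=5$, then $c_e=O(6)$. Indeed, the terms of degree at most $4$ are divisible by $\Pi^2$. Write the quintic term in monomial symmetric functions, with coefficients $a_{41},a_{32},a_{311},a_{221}$. Putting $t=s$ gives
\[
a_{41}=2a_{32}+a_{311}=a_{32}+a_{221}=2a_{41}+2a_{311}+a_{221}=0,
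\]
and this system has only the zero solution.

The part of degree $5$ in \eqref{e:second} is therefore $(s-t)^5$ times the sum of $|\gamma_+|^2/\delta^2$ and of those $\gamma_f^2$, $\gamma_e^2$ which occur. Since $(s-t)^5\ne0$, all the $\gamma$ vanish. Reading off the coefficient of $st$, we get $C(e_2,e_2,W)=0$ for all $W\perp e_1,e_2$.

Choose a unit $a\in\IM\Hq$ with $za\perp e_1,e_2$. By \eqref{e:vertical}, $\la e_1a,e_2\ra=0$. So $e_1\C_a+e_2\C_a$ is a null subspace of $(z\C_a)^\perp$, which has index $2$. Hence $e_2\in e_1\C_a$. Now $e_1\perp\xi\Hq$ because $Re_1=0$, so also $e_2\perp\xi\Hq$. Then $\la e_1,zb\ra=\la e_2,R(zb)\ra=0$ for all $b\in\IM\Hq$. The null vector $e_1$ thus lies in the positive definite space $(z\Hq)^\perp$, a contradiction.

\emph{Step 3: the null line.} Let $e,e'$ have size $3$. Then $c_+=\gamma_+(s-t)+O(2)$, and $c_f=O(3)$ if $N_f=1$. If $N_f=3$, then $c_f=\gamma_f\Pi+O(4)$. To see this, note that the terms of degree at most $2$ are divisible by $\Pi$. In degree $3$ there are seven monomials, and the substitutions $s=t$, $s=w$, $t=w$ impose six independent linear conditions on them. The part of degree $3$ in \eqref{e:second} is $(s-t)^3(|\gamma_+|^2/\delta^2+\sum\gamma_f^2)$. Hence
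\begin{equation}\label{e:orders}
c_+=O(2),\qquad c_f=O(3)\ \text{ if }N_f=1,\qquad c_f=O(4)\ \text{ if }N_f=3 .
\end{equation}
Let $U=U_\xi=\im S_\xi^2$. It is the null space of dimension $r$ spanned by the first vectors of the blocks of size $3$, and $S_\xi(U^\perp\cap T\tilde P)=U$. By \eqref{e:orders},
\begin{equation}\label{e:uu}
\la\nabla_We_1,e_1'\ra=-C(W,e_1,e_2')=0\qquad\text{for all }W .
\end{equation}
For $W=za$, \eqref{e:vertical} gives $\la e_1'a,e_1\ra=0$. So the $\F$-span of $U$ is null. Hence it is a line $\ell\F$.

\emph{Step 4: the line is constant.} It is constant along $z\IM\F$ by equivariance. Since $z\IM\F+U^\perp=T\mathcal T$, it remains to consider $W\in U^\perp\cap T\tilde P$ and $W\in E_+$.

In the first case $W$ is a combination of first and second vectors of blocks. By \eqref{e:orders} and $C(.,\ker R,\ker R)=0$, we have $C(W,e_1,.)=0$, so $\nabla_We_1\in\ker R$. For the same reasons $\la\nabla_We_1,f_1\ra=C(W,e_2,f_1)=0$ when $N_f=1$. Therefore
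\begin{equation}\label{e:du}
de_1(W)=\nabla_We_1\in U .
\end{equation}

A vector $\eta\in E_+$ moves $\xi$ and fixes $o$. Differentiating $S_\xi e_1=0$ and using \eqref{e:uu}, we find $S_\eta e_1=-S_\xi\,de_1(\eta)\in U$. Each $S_\xi^2$ is a positive definite combination of the tensors $e_1\otimes e_1'$. So $\tr(S_\xi^2S_\eta^2)=0$ for all $\eta\in\nu_P$, and this implies $U_\xi\perp U_{\xi'}$ for all $\xi,\xi'$ in our open set over the point $o$. The sum $\mathcal U$ of these spaces is thus null, and $\dim\mathcal U\le q$.

If $2r>q$, any two of the $U_\xi$ intersect, so they span the same $\F$-line. Otherwise $q=3$ and $r=1$. For $a$ in the plane given by $za\perp e_1$, we have $de_1(za)\in\mathcal U$, by \eqref{e:du} and $de_1(E_+)\subset\mathcal U$. By equivariance $de_1(za)\in e_1a+U$. So $\mathcal U$ is spanned by $e_1$ and these vectors $e_1a$, and again lies in one $\F$-line.

Thus $\ell\F$ is constant. As $Re_1=0$, we have $\xi\perp\ell\F$. As $U_\xi\subset U_0$, we have $S_\xi(U_0^\perp)\subset U_0$. Both statements extend by linearity to all $\xi\in\nu_P$.
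\end{proof}

This completes the proof of Theorem~\ref{t:structure}.

\section{The classification}

\subsection{Proof of Theorem~\ref{t:main}}
The models are closed analytic submanifolds, and they are isoparametric by Example~\ref{e:models}. It is enough to identify an open part of $M$ in each case of Theorem~\ref{t:structure}.

\emph{Case (i).} The field $\ell$ is a constant vector times a unit scalar. We may take $\la\ell,z\ra_\F=1$, and choose coordinates in which the constant vector is $(0,0,1)$. Then $h=1$ on $M$. Identify $M$ with the slice $\lambda=1$ of $\tilde M$. Its tangent space is $\ker S_\ell$, and the kernel of $dv$ on it is $\im S_\ell=\ell\IM\F$. All shape operators preserve these two spaces.

Let $M'=v(M)\subset\F^{n-1}$. The middle coordinates of the fields $x\in\N\cap\ell^\perp$ descend to parallel normal fields of $M'$, and they span its normal spaces. Their shape operators are those induced by $S_x$ on $\ker S_\ell/\im S_\ell$. So $M'$ is isoparametric, with totally real normal spaces. After a Heisenberg translation, $M'$ is open in $\nu^\perp\times L$ with $L\subset\nu$ admissible. This is (C).

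\emph{Case (ii).} Since its tangent spaces split, $\tilde M$ is locally a product $M_1\times M_2\subset E'\oplus E'^\perp$, where $E'=\F^{j,1}$. The factor $M_2$ is open in the $\nu_2$-factor $L$ of $L_P$, which is admissible. By \eqref{e:z}, $M_1$ consists of points $c_0o+x_1$ with $x_1\in\nu_1$. After rescaling, it projects to a submanifold of codimension $g$ in $\F H^j$.

If $g\le1$, this submanifold is open in $\F H^j$ or in a hypersurface at constant distance from $P$. If $g\ge2$, then $P=\R H^j$, $\nu_1=T\otimes\IM\Hq$ and $g=\min(j,3)$. The non-zero eigenvalues of $S_{x_1}$ are $\pm\sqrt{-1}$ times the singular values of $x_1$, which are therefore constant. In both cases the submanifold is open in an orbit $O$ of maximal dimension. This is (A).

\emph{Case (iii).} Choose coordinates with $\ell=(0,0,1)$. The vectors $\xi\in\nu_P$ have first coordinate zero. So passing to the middle coordinate $\hat\xi$ preserves $\la.,.\ra_\F$. In the Siegel domain, $P$ is the slice $\lambda=1$ of the cone over $\tilde P$, and its conormals are the forms $\la dv,\hat\xi\ra$. Its tangent vectors are orthogonal to $\ell\F$, so by (iii) its affine second fundamental form vanishes. After a Heisenberg translation, $P$ is therefore open in $\{v^\nu=0\}$, where $\nu=\{\hat\xi:\xi\in\nu_P\}$.

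Identify $M$ with the slice $\lambda>0$ of $\tilde M$. By \eqref{e:z}, $v^\nu/\sqrt h=\hat x_0$ on it. Its tangent space is the sum of $E_{\mathfrak a}$ and the space of $X\in T\tilde P$ with real first coordinate. For such $X$, the vector $do(X)$ has real first coordinate too. So it is orthogonal to $U_0=\ell\IM\F$, and
\[
dx_0(X)=-S_{x_0}do(X)\in U_0,\qquad d\hat x_0(X)=0 .
\]
Hence $\hat x_0$ has locally the same image as its restriction to a fibre of $o$. This image is open in the admissible submanifold $L=\hat L_P$. Comparing dimensions, we obtain (B). \qed

\subsection{Polar actions}
\begin{proof}[Proof of Theorem~\ref{t:polar}]
Let $H$ act polarly. A principal orbit $M$ is isoparametric, and the other orbits are its parallel and focal manifolds \cite{HLO,PT}. By Theorem~\ref{t:main} and Example~\ref{e:models}, $P$ is an orbit and $G_P$ preserves every orbit. Let $G$ be the identity component of the group of all isometries which preserve every orbit, and let $Q$ be its isotropy group at a point of $P$. Then $G=Q\,G_P$. The group $Q$ is connected, since $P$ is simply connected.

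In (A), $Q$ clearly normalizes $G_P$. In (B), which we obtained in case (iii), and in (C), the line $\ell\F$ is determined by $P$. So $Q$ fixes it, and again normalizes $G_P$. The slice representation of a polar action is polar, with the tangent space of a section as its section \cite{PT}. This space is totally real by Lemma~\ref{l:sections}.

Conversely, let $Q$ be as in the statement. In (B) and (C) we may assume that it fixes $(v,p)=(0,-\frac12)$. It also fixes $\ell\F$, so it acts linearly on $v$ and preserves $\nu$ and $h$. The principal orbits of $Q\,G_P$ then have the form (B) or (C), where $L$ is a principal orbit of $Q$ in $\nu$ and the level of $h$ in (C) is arbitrary.

In (A) the normal space of $P$ is $\nu_1\oplus\F^{n-j}$, where $\nu_1$ is its normal space in $\F H^j$. The orbits of the polar representation of $Q$ split accordingly \cite[Theorem 4]{Da}. The normal parts of the vector fields $\xi\mapsto\xi a$ are orthogonal to the totally real sections, hence tangent to the orbits. Together with the isotropy group of $G_P$, they generate on $\nu_1$ the orbits of the full connected isotropy group of $P$ in $\F H^j$. So the principal orbits of $Q\,G_P$ have the form (A).

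In each case the orbits near a principal one are its parallel submanifolds, so a section meets them orthogonally. By analyticity the complete section is orthogonal to the orbits everywhere. It meets all of them, being the exponential image of a normal space of an orbit. Thus the action is polar.
\end{proof}

\section{Appendix}

\begin{lemma}\label{l:rational}
Let $\varphi$ be a real function near $x_0\in E$ with $\la\nabla\varphi,\nabla\varphi\ra=0$. Let $a_0,\dots,a_J$ satisfy $a_0(x_0)\ne0$ and the transport equations
\[
2\la\nabla\varphi,\nabla a_j\ra+(\Box\varphi)a_j+\Box a_{j-1}=0,\qquad a_{-1}=0 .
\]
Then $a_j/a_0$ is a rational function of $\tau$ on the ray $x_0+\tau\nabla\varphi(x_0)$, for small $\tau\geq0$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ near $x_0$, and let $\sigma=\I k$. The function
\[
u(\tau,x)=\Big(\frac k\tau\Big)^{\dim E/2}\int\exp\Big(\sigma\Big[\frac{\la x-y,x-y\ra}{2\tau}+\varphi(y)\Big]\Big)\,\chi(y)\sum_j\sigma^{-j}a_j(y)\,dy
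\]
solves $2\sigma\partial_\tau u+\Box u=0$. For small $\tau>0$ the phase has a single critical point, given by $x=y+\tau\nabla\varphi(y)$. The critical value is $\varphi(y)=\varphi(x)$, because the integral curves of $\nabla\varphi$ are null lines. The inverse Hessian is $G=\tau(1+\tau\nabla^2\varphi(y))^{-1}$.

By the method of stationary phase \cite[Theorems 7.7.5, 7.7.6]{Ho}, as $k\to\infty$ a constant multiple of $u$ has an expansion $e^{\sigma\varphi}\sum\sigma^{-j}b_j(\tau,x)$, which may be differentiated. Here $\det(1+\tau\nabla^2\varphi(y))^{1/2}b_j$ is a polynomial in $G$ and in the derivatives of $\varphi,a_0,\dots,a_j$ at $y$, and it equals $a_j(y)$ when $G=0$. In particular $b_j/b_0$ is rational in $\tau$ for fixed $y$. Moreover,
\[
2\partial_\tau b_j+2\la\nabla\varphi,\nabla b_j\ra+(\Box\varphi)b_j+\Box b_{j-1}=0,\qquad b_j(0,.)=a_j .
\]
The functions $a_j$ solve the same initial value problems. So $b_j=a_j$, by induction on $j$.
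\end{proof}

\begin{lemma}\label{l:dim}
Let $P\subset\F H^n$ have, at $\pi(o)$, the tangent space $T$ and the normal space $\nu_P=\nu_1\oplus\nu_2$, where $\nu_1\perp\nu_2\F$. Suppose that for all $\xi=\xi_1+\xi_2\in\nu_P$
\[
\det(s-S_\xi)=s^{m_0}\prod_{j=1}^m(s^2+\kappa_j^2|\xi_1|^2),\qquad\kappa_j>0 .
\]
If $m=q$ or $(q,m)=(3,2)$, then $\dim\nu_1\le\dim T$.
\end{lemma}
\begin{proof}
Suppose $\dim\nu_1>d=\dim T$. For a unit $a\in\IM\F$, the map $\nu_1\to T$, $\xi\mapsto B_\xi a$, has a non-zero kernel $\nu^a=\nu_1\cap\nu_1a$, which is a $\C_a$-vector space. If $m=q$ this contradicts \eqref{e:rank}. So let $(q,m)=(3,2)$. By \eqref{e:rank}, $d\ge2$ and $\ker B_\xi=\R a$ for $0\ne\xi\in\nu^a$. In particular $\xi\mapsto B_\xi a$ is injective on $\nu^b$ when $b\perp a$.

If $d=2$, it follows that every $\nu^a$ has dimension $2$, and that $\nu_1=\nu^i\oplus\nu^j=\xi\C_i\oplus\xi'\C_j$. If $\xi'\in\xi\Hq$, then $B_\xi=0$. Otherwise $\nu^k=0$. Both are impossible, so $d\ge3$.

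Let $0\ne\xi\in\nu^a$. The generalized kernel $K_\xi$ of $S_\xi$ is Lorentzian of dimension $d-1$, and it contains the timelike vector $oa\in\ker S_\xi$. So $K_\xi=\ker S_\xi$. By \eqref{e:S} and a dimension count, $K_\xi$ projects onto $H_\xi=T\cap(\im B_\xi)^\perp$. Consequently
\begin{equation}\label{e:AH}
A_\xi H_\xi\subset\im B_\xi .
\end{equation}

For small $\epsilon$, all eigenvalues of $S_\xi+\epsilon S_\eta$ near $0$ are zero. By first order perturbation theory, the compressions $Z_\eta$ of the $S_\eta$, $\eta\in\nu_P$, to $K_\xi$ are nilpotent. We claim that they annihilate a common null vector. Since $\la Z_\eta(oa),oa\ra=0$, a non-zero compression has the form $Z=f\otimes y+y\otimes f$, with $f$ null and $y\perp f$ spacelike. Suppose $Z'$ is another one, with $\la f,f'\ra\ne0$. From $\tr Z^2Z'=\tr ZZ'^2=\tr ZZ'=0$ we get $y'\perp f$, $y\perp f'$ and $y\perp y'$. Then $Z+Z'$ permutes the lines of $f,y',f',y$ cyclically, so it is not nilpotent. This proves the claim.

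Let $f=oc+W$, $W\in T$, be the common null vector. Then $W\neq0$ and $\la c,a\ra\ne0$. For all $\eta\in\nu_P$ we have $\la W,B_\eta a\ra=-\la S_\eta f,oa\ra=0$, so $Wa\in T$. The plane $W\C_a$ is therefore orthogonal to all $B_\eta a$. Hence $\dim\nu^a\ge3$, and $\dim\nu^a\geq4$ by parity. This holds for every $a$.

Choose a unit $b\in\IM\Hq$ with $b\perp c$. It is not parallel to $a$. For a unit $b'\perp b$, the injective map $\xi'\mapsto B_{\xi'}b'$ on $\nu^b$ sends $\xi'\C_b$ onto $\im B_{\xi'}$. The preimage of $\im B_\xi$ has dimension at most $2$, so it misses some $\C_b$-line of $\nu^b$. Thus there is $0\neq\xi'\in\nu^b$ with
\[
\im B_{\xi'}\cap\im B_\xi=0 .
\]
The vectors $W,Wa$ are tangent and $\xi',\xi'b$ are normal, and $1,a,b,ba$ span $\Hq$. So $W\perp\xi'\Hq$, that is, $W\in H_{\xi'}$. By \eqref{e:S} and \eqref{e:AH}, $S_{\xi'}f\in\im B_{\xi'}$. This vector is orthogonal to $K_\xi$, so it also lies in $\im B_\xi$. Hence it vanishes. Now $f$ is a null vector of the Lorentzian space $K_{\xi'}$ which is orthogonal to the timelike vector $ob\in K_{\xi'}$. This is a contradiction.
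\end{proof}

\end{document}
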